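\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bA}{\mathbf A}
\newcommand{\bT}{\mathbf T}

\title{On short character sums over shifted primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the sum of $\chi(p+a)$ over the primes $p\le x$, where $\chi$ is a primitive character mod $q$. For prime $q$, Karatsuba proved in 1970 that there is cancellation when $x\ge q^{1/2+\epsilon}$. We obtain cancellation when $x\ge \exp((\log\log q)^{1+\epsilon})$, for every modulus and uniformly for $0<|a|\le x$. We also count the primitive roots of the form $p+a$ with $p\le q^\epsilon$. The main tools are the recently proved quasi-Riemann hypothesis, a determinant equation and the matrix Chernoff inequality.
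\end{abstract}

\maketitle

\section{Introduction and statements of results}

This paper concerns the values of a Dirichlet character at shifted primes. Let $\chi$ be a primitive character mod $q$ and let $a$ be a non-zero integer. A classical problem of Vinogradov is to show that
\begin{equation}\label{goal}
\sum_{p\le x}\chi(p+a)=o(\pi(x))
\end{equation}
with $x$ as small as possible in terms of $q$. For the Legendre symbol, this says that asymptotically half of the numbers $p+a$ are quadratic residues. One expects that $x=q^\epsilon$ is enough.

For prime $q$, Vinogradov \cite{Vin} proved \eqref{goal} when $x\ge q^{3/4+\epsilon}$, and Karatsuba \cite{Kar} lowered the exponent to $1/2+\epsilon$ (see \cite{KarS} for a survey). Composite moduli are treated in \cite{FGS}, \cite{Kerr} and \cite{Rak}. As far as we know, the exponent $1/2$ has not been improved for general prime $q$, even when $a=1$. The Generalised Riemann Hypothesis gives no direct help. After expanding $\chi(n+a)$ in multiplicative characters, it yields a bound of size about $(qx)^{1/2}$, which is trivial for $x\le q$.

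We prove the expected result for every fixed shift, and more generally for every shift no larger than the length of the sum.

\begin{theorem}\label{t1}
Let $\epsilon>0$, let $q$ be large and let $\chi$ be a primitive character mod $q$. If $\exp((\log\log q)^{1+\epsilon})\le x\le q$ and $0<|a|\le x$, then
\[
\sum_{p\le x}\chi(p+a)\ll_\epsilon \frac{\pi(x)}{(\log x)^{1/2-\epsilon}} .
\]
\end{theorem}

The exponent $1+\epsilon$ cannot be replaced by a number below $1$, since infinitely many primes $q$ have least quadratic non-residue $\gg\log q$. The theorem contains Vinogradov's conjecture on the least non-residue, so a strong input is to be expected. Ours is the zero-free half-plane $\Re s>7/8$ for Dirichlet $L$-functions, proved in the recent preprint \cite{QRH}. All three of our theorems rely on it.

In its own range Karatsuba's theorem remains stronger, as it saves a power of $q$ and allows any $a$ coprime to $q$. We prove nothing for shifts much larger than $x$. Note that \eqref{goal} for $x=q^\epsilon$ and all $a$ would put a non-residue in every interval of length $q^\epsilon$, which is a separate open problem.

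Our second result counts primitive roots among short runs of shifted primes. Karatsuba's estimate gives such a formula when $x\ge q^{1/2+\epsilon}$.

\begin{theorem}\label{t2}
Let $\epsilon>0$ and let $q\to\infty$ through the primes. Uniformly for $q^\epsilon\le x\le q$ and $0<|a|\le x$, we have
\[
\#\{p\le x:\ p+a\text{ is a primitive root mod }q\}=(1+o(1))\frac{\phi(q-1)}{q-1}\pi(x).
\]
\end{theorem}

Both theorems come from a bilinear estimate. Throughout the paper we write
\[
L=\log x,\qquad W=\exp((\log L)^3),\qquad
\Lambda^\sharp(u)=\sum_{d\le W}\frac{\mu(d)}{\phi(d)}c_d(u),
\]
where $c_d$ is the Ramanujan sum. This model for $\Lambda$ was used by Heath-Brown \cite{HB}.

\begin{theorem}\label{t3}
Fix $0<\delta<1/10$, $A>0$ and an integer $K\ge K_0(\delta,A)$. Let $0<|a|\le x$ and $L^\delta\log P\le\log B\le L^{1/2-\delta}$. Let $\cP\subset(\exp(L^\delta),P]$ and $\cB\subset(B,2B]$ be sets of primes not dividing $a$, with $\sum_{p\in\cP}1/p\ge1$. Let $\cR$ be the set of numbers $kb$, where $b\in\cB$ and $k$ is a product of $K$ distinct primes from $\cP$. Then for any $|\gamma(r)|\le1$ we have
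\[
\sum_{\substack{h\in\mathbb Z\\(h,a)=1}}\bigg|\sum_{\substack{r\in\cR\\ 1\le rh-a\le x}}\gamma(r)(\Lambda-\Lambda^\sharp)(rh-a)\bigg|\ll xL^{-A}.
\]
\end{theorem}

The closest earlier result is the marked Type II estimate for $mn-1$ in OpenAI's paper \cite{PD}, which has precedents in the work of Helfgott and Radziwi\l\l{} \cite{HR} and of Pilatte \cite{Pil}. Subsequently L\"u, Wang and Wu \cite{LWW} proved cancellation in $\sum_{p\le x}\mu(p+2)$. The preprint \cite{TP} also treats multiplicative functions at shifted primes and compares $\Lambda$ with a model. For a fixed shift, a form of \eqref{goal} may well follow from the methods of these papers together with \cite{QRH}. We use none of their theorems, and our argument allows the shift to be as large as $x$.

The outline of our Type II argument is that of \cite{PD}. Cauchy's inequality leads to a determinant equation. Multiplying it by auxiliary primes turns it into a graph of large degree, and divisibility by a prime is modelled by a random line modulo that prime. One then has to bound the norm of the minor arc part of the graph, which is done in \cite{PD} by a long expansion of signed moments.

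We replace that step by a short argument. Each vertex carries one extra prime $b$, much larger than the product of all its other primes. The graph then becomes a random submatrix of a matrix that can be estimated by Fourier analysis, and three applications of the matrix Chernoff inequality finish the job. To handle large shifts, we work in lattices of index $|a|$.

\section{Some linear algebra and notation}

The letters $p,\ell,b,b'$ denote primes, $\tau$ is the divisor function, and $e(t)=e^{2\pi it}$. We take $x$ to be large. Implied constants may depend on the fixed parameters, such as $\epsilon,\delta,A,K$, but never on $a$ or $q$. We recall that $|c_d(u)|\le(d,u)$. The function $\Lambda^\sharp(u)$ is a linear combination of phases $e(cu/d)$ with $d\le W$, and the absolute values of the coefficients sum to at most $W$.

We write $\|\cdot\|$ for the operator norm of a matrix. It is bounded by the Hilbert--Schmidt norm, and it does not increase on passing to a submatrix. If the entries are bounded by $1$, with at most $d_1$ non-zero entries in each row and at most $d_2$ in each column, then the norm is at most $(d_1d_2)^{1/2}$. We refer to this as Schur's test. For vectors in the plane, $\det(v,v')=v_1v_2'-v_2v_1'$.

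\section{Results used in the paper}

The first result is the quasi-Riemann hypothesis, with two standard consequences.

\begin{proposition}\label{qrh}
No Dirichlet $L$-function vanishes in $\Re s>7/8$. Consequently, for any character $\psi$ mod $l$, any real $t$, any $z\ge1$ and any $\epsilon>0$,
\begin{equation}\label{mob}
\sum_{n\le z}\mu(n)\psi(n)n^{it}\ll_\epsilon z^{9/10}(l(2+|t|))^\epsilon .
\end{equation}
If $\psi$ is non-principal, then also
\begin{equation}\label{pri}
\sum_{p\le z}\psi(p)\ll z^{9/10}(\log l)^2 .
\end{equation}
\end{proposition}
\begin{proof}
The half-plane is the main theorem of \cite{QRH}; see also \cite{Liu}. The explicit formula gives \eqref{pri}. Littlewood's argument (as in \cite[\S14.2]{Tit}) gives $1/L(s,\psi)\ll(l(2+|\Im s|))^\epsilon$ for $\Re s\ge0.88$, and \eqref{mob} follows from Perron's formula.
\end{proof}

\begin{proposition}\label{mvt}
For $T\ge1/8$, real $t_0$ and complex numbers $a_n$,
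\[
\sum_{\psi\bmod l}\int_{t_0}^{t_0+T}\Big|\sum_{n\le z}a_n\psi(n)n^{it}\Big|^2dt\ll(lT+z)\sum_{n\le z}|a_n|^2 .
\]
\end{proposition}
\begin{proof}
See Theorem 6.4 of \cite{Mon}.
\end{proof}

\begin{proposition}\label{sieve}
Let $I\subset[1,4x]$ be an interval of length at least $x^{1/2}$.
\begin{enumerate}
\item[(i)] If $r\le x^{1/10}$ and $(c,r)=1$, then $\sum_{u\in I,\,u\equiv c\ (r)}\tau(u)^2\ll|I|L^3/r$.
\item[(ii)] If $n_\ell\le\min(2,\ell-1)$ residue classes are removed for each prime $\ell\le x^{1/10}$, then $O(|I|\prod_\ell(1-n_\ell/\ell))$ integers of $I$ remain.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (i) is a case of Shiu's theorem \cite{Shiu}. Part (ii) is a case of Theorem 2.2 of \cite{HaRi}.
\end{proof}

Finally we need the matrix Chernoff inequality. Inequalities of this kind are a standard tool for random submatrices; see for instance \cite{RV}.

\begin{proposition}\label{chern}
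Let $X_i$ be finitely many independent random positive semidefinite $n\times n$ matrices. Suppose that $\|X_i\|\le\varrho$ always and that $\|\sum_i\mathbb EX_i\|\le m$. Then for $s>0$,
\[
\mathbb P\Big(\Big\|\sum_iX_i\Big\|>e^2m+s\varrho\Big)\le ne^{-s}.
\]
\end{proposition}
\begin{proof}
By Theorem 1.1 of \cite{Tro}, for $t\ge em$ the norm exceeds $t$ with probability at most $n(em/t)^{t/\varrho}$. Take $t=e^2m+s\varrho$.
\end{proof}

\section{Proof of Theorem \ref{t1}}

In this section and the next we assume Theorem \ref{t3}. Fix an integer $J\ge4$ and a number $A>0$. Put $\delta=1/(2J+4)$ and fix $K\ge K_0(\delta,A+1)$. Let $y_i=\exp(L^{i\delta})$. For $1\le i\le J$, let $\cP_i$ be the set of primes in $(y_i,y_{i+1}]$ that do not divide $a$, so that $\sum_{\ell\in\cP_i}1/\ell=\delta\log L+o(1)$. Let $\omega_i(n)$ count the primes of $\cP_i$ dividing $n$.

We call $n\ne0$ \emph{good} if there is a pair $(i,j)$ with
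\begin{equation}\label{pair}
j\ge i+2,\qquad \omega_i(n)\ge K,\qquad \omega_j(n)\ge1 .
\end{equation}
All other integers are \emph{bad}. We first show that bad integers are rare.

\begin{lemma}\label{bad}
We have
\[
\sum_{\substack{u\le x\\u+a\text{ bad}}}\big(\Lambda(u)+|\Lambda^\sharp(u)|\big)\ll xL^{-1/2+5\delta}.
\]
\end{lemma}
\begin{proof}
If $n\ne0$ is bad, then $\omega_i(n)<K$ for all but at most two indices $i$. Fix a set of $J-2$ indices and put $z=1/\log L$. Form a random set $\mathcal Q$ by including each prime of the corresponding $\cP_i$ independently with probability $1-z$. If $\omega_i(n)<K$ for all these indices, then $n$ has no prime factor in $\mathcal Q$ with probability at least $z^{KJ}$. Moreover
\[
\mathbb E\prod_{\ell\in\mathcal Q}(1-1/\ell)\ll L^{-(J-2)\delta}=L^{-1/2+4\delta}.
\]
We apply Proposition \ref{sieve}(ii) and take expectations. The classes $0$ and $-a$ are distinct mod $\ell\in\mathcal Q$, so the number of primes $u\le x$ with $u+a$ bad is $O(\eta x/L)$, where $\eta=(\log L)^{KJ}L^{-1/2+4\delta}$. Higher prime powers are negligible.

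In the same way, for $g\le W$ there are $O(\eta x/g)$ multiples $u\le x$ of $g$ with $u+a$ bad. Since $|c_d(u)|\le\sum_{g|(d,u)}g$, the contribution of $|\Lambda^\sharp|$ is $\ll\eta x\sum_{d\le W}\tau(d)/\phi(d)\ll\eta x(\log L)^6$.
\end{proof}

On the good integers we can replace $\Lambda$ by its model.

\begin{lemma}\label{good}
Let $f:\mathbb Z\to\mathbb C$ satisfy $|f|\le1$, and $f(mn)=f(m)f(n)$ for coprime $m,n$. Then
\[
\sum_{\substack{u\le x,\ (u,a)=1\\u+a\text{ good}}}(\Lambda-\Lambda^\sharp)(u)f(u+a)\ll xL^{-A}.
\]
\end{lemma}
\begin{proof}
We use a variant of Ramar\'e's identity. Given $j\ge i+2$ and $h\ne0$, take the vector $(\omega_1(h),\dots,\omega_J(h))$, and add $K$ to its $i$th entry and $1$ to its $j$th entry. If $(i,j)$ is the lexicographically first pair satisfying \eqref{pair} for the new vector, put
\[
C_{ij}(h)=\binom{\omega_i(h)+K}{K}^{-1}(\omega_j(h)+1)^{-1}.
\]
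Otherwise, and also for $h=0$, put $C_{ij}(h)=0$. If $n$ is not divisible by the square of a prime in $\bigcup_i\cP_i$, then
\begin{equation}\label{ram}
f(n)1_{n\text{ good}}=\sum_{j\ge i+2}\ \sum_{n=kbh}f(kb)f(h)C_{ij}(h).
\end{equation}
Here $b\in\cP_j$, and $k$ runs over the products of $K$ distinct primes of $\cP_i$. There are $O(x/y_1)$ other $n\in[-x,2x]$. For these both sides are $O(L^{K+1})$, so they may be ignored.

Insert \eqref{ram} with $n=u+a$, and note that $(u,a)=1$ if and only if $(h,a)=1$. Split $b$ into $O(L)$ ranges $(B,2B]$. Then $L^\delta\log y_{i+1}\le\log B\le L^{(J+1)\delta}=L^{1/2-\delta}$, so Theorem \ref{t3} applies to each range.
\end{proof}

We can now prove Theorem \ref{t1}. Take $A=1$, and take $J$ so large that $5\delta<\epsilon$. The two lemmas give
\[
L\sum_{p\le x}\chi(p+a)=\sum_{\substack{a<n\le x+a\\(n,a)=1}}\Lambda^\sharp(n-a)\chi(n)+O(xL^{-1/2+\epsilon}).
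\]
Expand $\Lambda^\sharp$ into phases $e(cn/d)$. Split the sum according to $g=(n,d)$, and expand each phase in characters mod $d/g$. This bounds the sum on the right by
\[
O\Big(W^2\max_{\psi}\max_{t\le2x}\Big|\sum_{n\le t}\psi(n)\Big|\Big).
\]
Here $\psi$ is the product of $\chi$, the principal character mod $|a|$, and a character of modulus at most $W$. It has modulus at most $q^3$, and it is non-principal because $\chi$ is primitive and $W<q$.

Let $z=\exp(L/(\log L)^4)$. There are $O(x\exp(-\frac12(\log L)^4))$ integers up to $2x$ that are $z$-smooth (see \cite[\S III.5.1]{Ten}). We write every other $n$ as $pm$, where $p>z$ is its largest prime factor, and apply \eqref{pri} to the sum over $p$. These $n$ contribute
\[
\ll(\log q)^2\sum_{m\le2x/z}(x/m)^{9/10}\ll xz^{-1/10}(\log q)^2 .
\]
As $\log\log q\le L^{1/(1+\epsilon)}$, both contributions are $O(xW^{-3})$. This proves Theorem \ref{t1}.

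\section{Proof of Theorem \ref{t2}}

Now $L\asymp\log q$. Fix a large $s$, and use the notation of the previous section with $J=8$ and $A=2s+3$. We claim that for every non-principal $\chi$ mod $q$,
\begin{equation}\label{strong}
\sum_{\substack{p\le x\\p+a\text{ good}}}\chi(p+a)\log p\ll xL^{-A}.
\end{equation}
By Lemma \ref{good} it suffices to bound the corresponding sum with $\Lambda^\sharp$. Insert \eqref{ram} and fix $k$ and $h$. The inner sum is $\sum_b\chi(b)\Lambda^\sharp(kbh-a)$, taken over the primes $b\nmid a$ in a subinterval of $(y_1,t]$, where $t=2x/(k|h|)$. Expand $\Lambda^\sharp$ in characters as before. By \eqref{pri}, the inner sum is $O(W^2L^2ty_1^{-1/10})$. Summing over $k$ and $h$ proves \eqref{strong}.

Give weight $\log p$ to each $p\le x$ for which $p+a$ is good and not divisible by $q$. By Lemma \ref{bad}, the omitted primes have $\sum\log p\ll xL^{-1/4}$, so the total weight is $\Theta=(1+o(1))x$. For $d\mid q-1$, \eqref{strong} shows that the $p$ for which $p+a$ is a $d$th power mod $q$ have weight $\Theta/d+O(xL^{-A})$.

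We sift by the primes $\ell\mid q-1$ with $\ell\le z=(\log q)^2$. By the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} at level $z^s$, the remaining weight is
\[
(1+O(e^{-s}))\,\Theta\prod_{\ell|q-1,\ \ell\le z}(1-1/\ell)+O(z^sxL^{-A}),
\]
where the first implied constant is absolute. There are at most $\log q$ larger prime factors of $q-1$. Together they remove weight $O(x/\log q)$, and they change the product by a factor $1+O(1/\log q)$.

Replacing the weight $\log p$ by $L$ costs $O(x/L)$. Since $\phi(q-1)/(q-1)\gg1/\log\log q$, all the additive errors are negligible. As $s$ is arbitrary, Theorem \ref{t2} follows.

\section{Proof of Theorem \ref{t3}}

\subsection{Reduction to a Type II sum}
Put $\nu=-a$ and $y=\exp(L^\delta)$. At the cost of a factor $L$, we may assume that $k\in(H,2H]$. Then $\cR\subset(R,4R]$, where $R=HB=x^{o(1)}$. For a real function $F$ on the integers, define
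\begin{align*}
\cE(F)&=\sum_{(h,\nu)=1}\Big|\sum_{r\in\cR}\gamma(r)F(\nu+rh)\Big|,\\
\cV(F)&=\sum_{\substack{r,r'\in\cR\\(r,r')=1}}\gamma(r)\overline{\gamma(r')}\sum_{h\in\mathbb Z}F(\nu+rh)F(\nu+r'h).
\end{align*}

\begin{lemma}\label{cauchy}
If $F$ is supported on $[1,4x]$ and $F(u)\ll W\tau(u)$, then
\[
\cE(F)\ll(x|\cV(F)|/R)^{1/2}+xy^{-1/3}.
\]
\end{lemma}
\begin{proof}
Only $h\ll x/R$ occur. Apply Cauchy's inequality and drop the condition $(h,\nu)=1$. There are $O(R^2/y)$ pairs $r,r'$ with a common factor, and by Proposition \ref{sieve}(i) each contributes $O(W^2L^3x/R)$ to the expanded square.
\end{proof}

With $U=x^{1/10}$, Vaughan's identity reads $\Lambda=\Lambda_{\le U}+\Lambda^{I}+\Lambda^{II}$, where
\[
\Lambda^I=\mu_{\le U}*\log-\mu_{\le U}*\Lambda_{\le U}*1,\qquad
\Lambda^{II}=\mu_{>U}*(\Lambda_{>U}*1).
\]
Trivially $\cE(\Lambda_{\le U})\ll RUL$. The next lemma deals with $\Lambda^I$.

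\begin{lemma}\label{typeI}
We have $\cE((\Lambda^I-\Lambda^\sharp)1_{[1,x]})\ll xL^{-A}$.
\end{lemma}
\begin{proof}
We have $\Lambda^I(u)=(\log u)\sum_{n|u}f_1(n)+\sum_{n|u}f_2(n)$, where $f_1=\mu_{\le U}$ and $f_2=-\mu_{\le U}\log-\mu_{\le U}*\Lambda_{\le U}$. The identity $1_{n|u}=n^{-1}\sum_{d|n}c_d(u)$ gives
\[
\Lambda^I(u)=\sum_{d\le U^2}\big(\hat f_1(d)\log u+\hat f_2(d)\big)c_d(u),\qquad
\hat f_i(d)=\sum_{n:\,d|n}\frac{f_i(n)}n\ll\frac{L^2}d .
\]
For $d\le W$, the prime number theorem with its classical error term gives
\[
\sum_{n\le U,\ d|n}\frac{\mu(n)}n\ll e^{-L^{1/3}},\qquad
-\sum_{n\le U,\ d|n}\frac{\mu(n)\log n}n=\frac{\mu(d)}{\phi(d)}+O(e^{-L^{1/3}}).
\]
The remaining part of $\hat f_2(d)$ is $-\sum_{m\le U}\Lambda(m)m^{-1}\hat f_1(d/(d,m))\ll Le^{-L^{1/3}}$. Hence the terms with $d\le W$ sum to $\Lambda^\sharp(u)+O(e^{-L^{1/4}})$. Let $F$ be the sum of the terms with $d>W$, restricted to $[1,x]$. By Lemma \ref{cauchy} it suffices to bound $\cV(F)$.

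Fix coprime $r,r'\in\cR$, and let $\mathfrak c(d,d')$ be the mean value of $c_d(\nu+rh)c_{d'}(\nu+r'h)$ over $h$ mod $dd'$. By partial summation, the sum over $h$ in $\cV(F)$ is
\[
\ll L^6\Big(\frac xR\sum_{d,d'>W}\frac{|\mathfrak c(d,d')|}{dd'}+U^8\Big).
\]
The mean value factors over the primes. Suppose $\ell^i\|d$ and $\ell^{i'}\|d'$. If $\ell\nmid rr'$, the local factor is $1_{i=i'}c_{\ell^i}(\nu(r-r'))$. If $\ell\mid r$, then $\ell\nmid\nu r'$ and the local factor is $\mu(\ell^i)1_{i'=0}$. The case $\ell\mid r'$ is symmetric.

Thus $\mathfrak c(d,d')$ vanishes unless $d=d_0d_1$ and $d'=d_0d_1'$ with $d_1\mid r$ and $d_1'\mid r'$. In that case it has size at most $(d_0,n_0)$, where $n_0=|\nu(r-r')|\in[1,x^2]$. The terms with $d_1d_1'>1$ gain a factor $O(1/y)$, and the others have $d_0>W$. With $\sigma=1/\log L$, we obtain
\[
\sum_{d,d'>W}\frac{|\mathfrak c(d,d')|}{dd'}\ll(W^{-\sigma}+y^{-1})\sum_{d_0}\frac{(d_0,n_0)}{d_0^{2-\sigma}}\ll W^{-\sigma}\sum_{g|n_0}g^{\sigma-1}.
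\]
As $n_0$ has $O(L)$ prime factors, the last sum is $(\log L)^{O(1)}$. Since $W^{-\sigma}=L^{-\log L}$, the lemma follows.
\end{proof}

The main work lies in the following estimate.

\begin{lemma}\label{typeII}
Let $x^{1/10}\le M\le N$, and suppose that $X=MN$ lies in $[xL^{-C},x]$ for a fixed $C$. Let $\alpha,\beta$ be real sequences bounded by $1$, supported on the integers coprime to $\nu$ in $(M,2M]$ and $(N,2N]$ respectively. Suppose that one of them is the restriction of $\mu(n)1_{(n,\nu)=1}$ to an interval. Then
\[
\cV(\alpha*\beta)\ll xRL^{3-\delta K/4}.
\]
\end{lemma}

This implies Theorem \ref{t3}. Indeed, split both variables $m,n$ of the convolution $\Lambda^{II}$ into intervals of relative length $L^{-A-4}$. Keep the $O(L^{2A+10})$ boxes that lie inside the region $xL^{-A-4}\le mn\le x$. The other pairs with $mn\le x$ have $mn$ in one of two intervals of length $O(xL^{-A-4})$, so by Proposition \ref{sieve}(i) they contribute $O(xL^{-A})$ to $\cE$. Only $m,n$ coprime to $\nu$ occur in $\cE$, and $0\le\Lambda_{>U}*1\le L$. So Lemmas \ref{cauchy} and \ref{typeII} handle the retained boxes once $K$ is large.

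The rest of the paper proves Lemma \ref{typeII}.

\subsection{The determinant equation}
Write $r=kb$ and $r'=k'b'$. In $\cV$ we have $b\ne b'$. Averaging over all partitions $\cB=\cB_1\sqcup\cB_2$, we may therefore restrict to $b\in\cB_1$ and $b'\in\cB_2$ for one partition, at the cost of a factor $4$. For coprime $r,r'$, a pair $(u,u')$ has the form $(\nu+rh,\nu+r'h)$ if and only if
\begin{equation}\label{unpadded}
ru'-r'u=\nu(r-r').
\end{equation}

We multiply this equation by auxiliary primes. Let $\lambda=\lfloor L^{\delta/2}\rfloor$, let $V=\sum_{p\in\cP}1/p\ll\log L$, and put $\Xi=V^\lambda/\lambda!$. Let $\Xi(k,k')$ be the sum of $1/D$ over the products $D$ of $\lambda$ distinct primes of $\cP$ that do not divide $kk'$. If $\lambda$ primes are drawn independently with probabilities $1/(pV)$, then they are distinct and coprime to $kk'$ with probability $1-O(\lambda^2/y)$. Hence $\Xi(k,k')\ge\Xi/2$.

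Insert $1=\Xi(k,k')^{-1}\sum_D1/D$ into our sum, and split $D$ into $O(L)$ ranges $(D_0,2D_0]$. Fix a range that occurs and put $G=D_0H$. Let $\cS$ be the set of products of $\lambda+K$ distinct primes of $\cP$ that lie in $(G,4G]$. Then
\begin{equation}\label{sizes}
|\cS|\le4G\frac{V^{\lambda+K}}{(\lambda+K)!}\le4G\,\Xi\,(V/\lambda)^K,\qquad G,\ |\cS|,\ L=B^{o(1)}.
\end{equation}
The last assertion holds because $\log G\ll\lambda\log P\le L^{-\delta/2}\log B$.

For $S,S'\in\cS$, write $D=(S,S')$, $k=S/D$ and $k'=S'/D$. Call $S,S'$ \emph{adjacent} if $D$ has $\lambda$ prime factors, $D\in(D_0,2D_0]$ and $k,k'\in(H,2H]$. Each $S$ is adjacent to $O(\lambda^KH)$ others. For adjacent pairs put $\varpi(S,S')=\Xi D_0/(2D\,\Xi(k,k'))\in[0,1]$. For other pairs put $\varpi(S,S')=0$.

A \emph{row} is a tuple $(S,b,m,n)$ with $S\in\cS$, $b\in\cB_1$, $m\in(M,2M]$, $n\in(N,2N]$ and $(mn,\nu)=1$. Its vector is $v=(Sbm,n)$. With $Y=GBM$, we have $Y<v_1\le16Y$. A \emph{column} $(S',b',m',n')$ and its vector $v'$ are defined in the same way, with $b'\in\cB_2$. For $u=m'n$ and $u'=mn'$, equation \eqref{unpadded} multiplied by $D$ becomes
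\begin{equation}\label{edge}
\det(v,v')=\nu(Sb-S'b').
\end{equation}
Give each pair consisting of a row and a column the weight
\begin{equation}\label{weight}
\varpi(S,S')\gamma(kb)\overline{\gamma(k'b')}\,\alpha(m)\beta(n)\alpha(m')\beta(n'),
\end{equation}
and let $\cW$ be the total weight of the solutions of \eqref{edge}. Our range of $D$ contributes exactly $2\cW/(\Xi D_0)$. We shall prove that
\begin{equation}\label{target}
\cW\ll L\lambda^{K/2}|\cS|Bx .
\end{equation}
By \eqref{sizes} this gives $\cV(\alpha*\beta)\ll L^2V^K\lambda^{-K/2}Rx$, and hence Lemma \ref{typeII}. In proving \eqref{target}, any term of size $O(Bx)$ is negligible.

Put $s(v)=\log(v_2/v_1)$ and $\Delta=8\min(1,|\nu|/X)$, so that $|\nu|/x\ll\Delta\ll|\nu|/X$. Equation \eqref{edge} implies $|s(v')-s(v)|\le\Delta$. Fix a smooth function $w_0:\mathbb R\to[0,1]$ that is supported on $[-2,3]$ and equals $1$ on $[-1,2]$. Then $w(t)=\int_0^1w_0(t+t')\,dt'$ equals $1$ on $[-1,1]$. Hence $\cW$ is the sum, over all pairs with $\nu\mid\det(v,v')$, of \eqref{weight} multiplied by
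\[
w\Big(\frac{s(v')-s(v)}\Delta\Big)\int_{\mathbb R/\mathbb Z}e\Big(\theta\Big(\frac{\det(v,v')}\nu-Sb+S'b'\Big)\Big)d\theta .
\]
Let $Q=B^{1/2000}$. Let $\mathfrak M$ be the union of the arcs $|\theta-c/d|\le Q/(dB)$ with $d\le Q$ and $(c,d)=1$, and let $\mathfrak m$ be its complement. Splitting the integral gives $\cW=\cW_{\mathfrak M}+\cW_{\mathfrak m}$. The measure of $\mathfrak M$ is $O(Q^2/B)$, so for integers $j$,
\begin{equation}\label{kappa}
\kappa(j):=\int_{\mathfrak m}e(\theta j)\,d\theta=1_{j=0}+O(Q^2/B).
\end{equation}

\subsection{The major arcs}
Fix $S,S'$ and $\theta=c/d+\vartheta\in\mathfrak M$. Put $g=Sbu'$ and $g'=S'b'u$. These numbers are coprime to $\nu$ and have size $\asymp GBX$. Also $\det(v,v')=g-g'$ and $s(v')-s(v)=\log(g/g')$. We absorb $e(\theta(S'b'-Sb))$ into the coefficients of $b$ and $b'$.

Let $d_1$ be the largest divisor of $d$ composed of primes dividing $\nu$, and put $l=d_1|\nu|$. Then $\nu\mid g-g'$ if and only if $g'\equiv(1+j\nu)g\pmod l$ for some $j$ mod $d_1$, which is then unique. Fix $j$ and the classes of $b,b',u,u'$ mod $d$. This can be done in at most $Q^5$ ways, and it determines $(g-g')/\nu$ mod $d$. We detect the congruence mod $l$ by characters.

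What remains is the smooth factor $w(t)e(\vartheta(g-g')/\nu)$, where $t=\Delta^{-1}\log(g/g')$. Writing $g=GBXe^{\sigma}$, we have
\[
\frac{\vartheta(g-g')}\nu=\frac{\vartheta GBX\Delta}{\nu}\cdot e^\sigma\frac{1-e^{-\Delta t}}\Delta .
\]
The first factor on the right is $O(QG)=O(Q^2)$. So, after inserting a fixed smooth cutoff in $\sigma$, our smooth factor has Fourier transform in $(\sigma,t)$ of size
\[
O_i\big(Q^{2i}(1+|t_1|+|t_2|)^{-i}\big)\qquad\text{for every }i\ge0.
\]
Fourier inversion expresses it through the functions $g^{i(t_1+t_2/\Delta)}g'^{-it_2/\Delta}$. The range $|t_1|+|t_2|>x^{1/2}$ is negligible. On the rest we use the bound with $i=4$, split $t_2$ into unit intervals and apply Cauchy's inequality. With $T=1/\Delta$, this gives
\begin{equation}\label{major}
\cW_{\mathfrak M}\ll1+\frac{|\cS|^2Q^{15}}B\sup\frac1{\phi(l)T}\sum_{\psi\bmod l}\int_{t_0}^{t_0+T}|\Gamma(\psi,t)E(\psi,t)|^2dt .
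\end{equation}
Here
\[
\Gamma(\psi,t)=\sum_{b\in\cB}\gamma_b\psi(b)b^{it},\qquad
E(\psi,t)=\sum_{u\equiv u_0\ (d)}(\alpha*\beta)(u)\psi(u)u^{it},
\]
and the supremum is over $d\le Q$, $u_0$ mod $d$, $|\gamma_b|\le1$ and $|t_0|\le x^2$. Note that $X\ll lT\ll Qx$.

Following Matom\"aki and Radziwi\l\l{} \cite{MR}, we split according to the size of $\Gamma$. By Proposition \ref{mvt}, the pairs $(\psi,t)$ with $|\Gamma|\le B^{1-1/200}$ contribute $O(B^{2-1/100}xL^4)$ to the supremum.

To count the other pairs, apply Proposition \ref{mvt} to $\Gamma^j$, where $j=\lceil\log(lT)/\log B\rceil\ll L^{1-\delta}$. The squares of the coefficients of $\Gamma^j$ sum to at most $j!B^j$. So these pairs have total measure $\ll(2j)^jB^{j/100}\le x^{1/100+o(1)}$.

To bound $E$, we sum first over the variable carrying $\mu$, which lies in at most $d$ classes mod $d$. In each class we remove the common factor with $d$, expand in characters and use \eqref{mob}. As $M,N\ge x^{1/10}$, we get $E\ll x^{1-1/100+o(1)}$. Hence the pairs with large $\Gamma$ contribute at most $x^{1-1/100+o(1)}$ to the supremum.

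Thus \eqref{major} gives $\cW_{\mathfrak M}\ll xQ^{15}B^{1-1/100+o(1)}$, which is negligible.

\subsection{A random submatrix}
Let $\xi,z\in\mathbb Z^2$. We say that $\xi$ \emph{selects} $z$ at the prime $\ell$ if $\xi\not\equiv0$ and $\xi\cdot z\equiv0\pmod\ell$. The vectors selected at $\ell$ lie on one line through the origin mod $\ell$, and a linear form on this line is either zero or injective. This gives the following fact.
\begin{itemize}
\item[$(*)$] Given $\xi$, $z$ and $c\not\equiv0\pmod\ell$, at most one class $z'$ mod $\ell$ is selected at $\ell$ and satisfies $\det(z,z')\equiv c\pmod\ell$.
\end{itemize}

\begin{lemma}\label{random}
Suppose that $4G\le Z_2\le Z_1\le B^{3/4}$ and $Z_1Z_2\ll GB$. Let $\Omega$ be the set of non-zero $z\in\mathbb Z^2$ with $|z_1|\le Z_1$ and $|z_2|\le Z_2$. For $\xi\in\mathbb Z^2$, define a matrix $\bT(\xi)$ as follows. Its rows are indexed by the $(S,b,z)\in\cS\times\cB_1\times\Omega$ such that $\xi$ selects $z$ at every prime factor of $Sb$. Its columns are indexed in the same way with $\cB_2$, and its entries are
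\begin{equation}\label{entry}
\varpi(S,S')\gamma(kb)\overline{\gamma(k'b')}\,\kappa(\det(z,z')-Sb+S'b').
\end{equation}
Then $\|\bT(\xi)\|\ll L\lambda^{K/2}$ for all but $O(B^{-10}Y^2)$ of the $\xi\in[-Y,Y]^2$.
\end{lemma}

\begin{proof}
First let the residues of $\xi$ modulo the primes of $\cP\cup\cB$ be independent and uniform, and condition on the residues at $\cP$. Let $\bA$ be the larger matrix with entries \eqref{entry} in which selection is required only at the primes of $S$ and $S'$. It has at most $B^{2+o(1)}$ rows and columns.

For $b\in\cB$, let $\Pi_b$ be the coordinate projection onto the indices $(S,b,z)$ for which $z$ is selected at $b$. These projections are independent. Since $2Z_1<b$, each has rank at most $|\cS|(2Z_1+1)\le B^{3/4+o(1)}$. Put $\Pi=\sum_{b\in\cB_1}\Pi_b$ and $\Pi'=\sum_{b'\in\cB_2}\Pi_{b'}$, so that $\|\bT\|=\|\Pi\bA\Pi'\|$. No $z\in\Omega$ vanishes mod $b$, so the diagonal matrices $\mathbb E\Pi$ and $\mathbb E\Pi'$ have entries at most $1/B$.

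We claim that for all values of the projections,
\begin{equation}\label{three}
\|\bA\|\le B,\qquad \|\Pi_b\bA\|^2+\|\bA\Pi_{b'}\|^2\ll\lambda^KB,\qquad \|\Pi_b\bA\Pi_{b'}\|\ll1 .
\end{equation}

By Dirichlet's theorem, every $\theta\in\mathfrak m$ is within $d^{-2}$ of a reduced fraction with denominator $Q<d\le B/Q$. The matrix $(e(\theta ij))$, with $|i|\le Z_1$ and $|j|\le Z_2$, therefore has squared norm
\[
\ll\sum_{|i|\le2Z_1}\min\big(Z_2,\|\theta i\|_{\mathbb R/\mathbb Z}^{-1}\big)\ll L\Big(\frac{Z_1Z_2}d+Z_1+d\Big)\ll\frac{LGB}Q .
\]
The matrix $(e(\theta\det(z,z')))_{z,z'\in\Omega}$ is a submatrix of the tensor product of this matrix and its adjoint. So its norm is $O(LGB/Q)$.

For fixed $S,S'$, the corresponding part of $\bA$ pairs two vectors $f,f'$ to give $\varpi(S,S')$ times
\[
\int_{\mathfrak m}\sum_{z,z'}e(\theta\det(z,z'))\Big(\sum_bf(b,z)\gamma(kb)e(-\theta Sb)\Big)\Big(\sum_{b'}f'(b',z')\overline{\gamma(k'b')}e(\theta S'b')\Big)d\theta .
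\]
By Cauchy's inequality and Parseval's identity, this is $O(LGB\|f\|_2\|f'\|_2/Q)$. Hence $\|\bA\|\ll|\cS|LGB/Q$, which gives the first bound in \eqref{three}.

Next use \eqref{kappa} to write $\bA=\bA_0+\bA_1$. The entries of $\bA_1$ are $O(Q^2/B)$. The entries of $\bA_0$ are bounded by $1$, and they vanish unless $S,S'$ are adjacent and
\begin{equation}\label{local}
\det(z,z')=Sb-S'b'.
\end{equation}
Hilbert--Schmidt norms give $\|\Pi_b\bA_1\|^2,\|\bA_1\Pi_{b'}\|^2\le Q^4B^{3/4+o(1)}$ and $\|\Pi_b\bA_1\Pi_{b'}\|\le Q^2B^{-1/4+o(1)}$. These bounds are acceptable.

Now fix a row index $(S,b,z)$ of $\bA_0$ and an adjacent $S'=Dk'$. For $\ell\mid D$, selection leaves at most $\ell$ classes for $z'$ mod $\ell$. For $\ell\mid k'$ we have $\ell\nmid Sb$, so \eqref{local} and $(*)$ leave at most one class. Thus $z'$ lies in at most $D$ classes mod $S'$. As $Z_2\ge S'$, there are $O(DZ_1Z_2/G^2)=O(B/H)$ choices for $z'$, and each determines $b'$. Summing over $S'$, we see that each row of $\bA_0$ has $O(\lambda^KB)$ non-zero entries.

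Moreover, at most one of these entries lies in the range of a given $\Pi_{b'}$. Indeed, $(*)$ determines $z'$ mod $b'$ and hence $z'$ itself, and then \eqref{local} determines $S'$. The same statements hold for columns. Schur's test now completes the proof of \eqref{three}.

We apply Proposition \ref{chern} three times, always with $s=L$.
\begin{enumerate}
\item The matrices $\bA^*\Pi_b\bA$, for $b\in\cB_1$, have $m\le B$ and $\varrho\ll\lambda^KB$. This gives $\|\Pi\bA\|^2\ll L\lambda^KB$.
\item Fix $b'$ and a possible value of $\Pi_{b'}$, for which there are $O(B^3)$ choices in all. The matrices $\Pi_{b'}\bA^*\Pi_b\bA\Pi_{b'}$, for $b\in\cB_1$, have $m\ll\lambda^K$ and $\varrho\ll1$. This gives $\|\Pi\bA\Pi_{b'}\|^2\ll\lambda^K+L$ for every choice.
\item Condition on a value of $\Pi$ for which the conclusions of (1) and (2) hold. The matrices $\Pi\bA\Pi_{b'}\bA^*\Pi$, for $b'\in\cB_2$, have $m\ll L\lambda^K$ and $\varrho\ll\lambda^K+L$.
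\end{enumerate}
We conclude that $\|\bT\|\le C_1L\lambda^{K/2}$ for some constant $C_1$, outside an event of probability $O(B^6e^{-L})$.

It remains to pass to integer vectors $\xi$. Let $j=\lceil7\log B\rceil$. As $\log B\le L^{1/2-\delta}$, we have $B^{O(j)}=x^{o(1)}$. Using the trivial bound $\|\bT\|\le B^3$ on the exceptional event, we find that
\[
\mathbb E\operatorname{tr}(\bT\bT^*)^j\le B^3(C_1L\lambda^{K/2})^{2j}+1 .
\]
The trace is a sum of $B^{O(j)}$ terms. Each term is a constant of modulus at most $1$, multiplied by the indicator of a condition on $\xi$ modulo an integer of size $B^{O(j)}$. So the average of the trace over $\xi\in[-Y,Y]^2\cap\mathbb Z^2$ differs from its expectation by at most $B^{O(j)}/Y\le1$. By Markov's inequality, the proportion of these $\xi$ with $\|\bT(\xi)\|>eC_1L\lambda^{K/2}$ is $O(B^3e^{-2j})=O(B^{-11})$.
\end{proof}

\subsection{The minor arcs}
For a reduced class $\rho$ mod $\nu$, let $\mathcal L_\rho=\{v\in\mathbb Z^2:v_2\equiv\rho v_1\pmod\nu\}$. The vector of each row or column lies in exactly one such lattice. Two of these vectors lie in the same lattice if and only if $\nu$ divides their determinant.

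For $\sigma\in\mathbb R$, the \emph{block} $(\rho,\sigma)$ consists of the rows with $v\in\mathcal L_\rho$ and $s(v)\in[\sigma,\sigma+\Delta]$, together with the columns with $v'\in\mathcal L_\rho$ and $s(v')\in[\sigma-2\Delta,\sigma+3\Delta]$. We measure sets of blocks by $\sum_\rho\int d\sigma/\Delta$. Each row then belongs to a set of blocks of measure $1$, and each column to a set of measure $5$.

The \emph{block sum} is the sum, over the rows and columns of a block, of \eqref{weight} multiplied by
\[
w_0\Big(\frac{s(v')-\sigma}\Delta\Big)\kappa\Big(\frac{\det(v,v')}\nu-Sb+S'b'\Big).
\]
By the definition of $w$, the integral of the block sums is $\cW_{\mathfrak m}$.

We need only consider blocks containing a row, and for these $e^\sigma\asymp N/Y$. All the vectors of such a block lie in a parallelogram $|v_1|\le16Y$, $|v_2-e^\sigma v_1|\ll\Delta N$. Choose a basis $(\xi_1,\eta_1),(\xi_2,\eta_2)$ of $\mathcal L_\rho$ that attains the successive minima of this parallelogram and has determinant $\nu$. By Minkowski's second theorem and Cramer's rule, there are $Z_1\ge Z_2$ in $\{2^j:j\in\mathbb Z\}$ such that the vectors of the block have coordinates $|z_i|\le Z_i$ in this basis, and
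\begin{equation}\label{basis}
\xi_i\ll\frac Y{Z_i},\quad \eta_i\ll\frac N{Z_i},\quad \eta_i-e^\sigma\xi_i\ll\frac{\Delta N}{Z_i},\quad Z_1Z_2\asymp\frac{\Delta YN}{|\nu|}.
\end{equation}
In particular $Z_1Z_2\ll GB$ and $Z_1Z_2=B^{1+o(1)}$.

Since $(1,\rho)\in\mathcal L_\rho$, the entries of $\xi=(\xi_1,\xi_2)$ are coprime. A row of the block is determined by $(S,b,z)$, and it satisfies $\xi\cdot z=Sbm$. Equation \eqref{edge} becomes \eqref{local}. If $Z_2\ge1$, the block has at most $B^{1+o(1)}$ rows and columns, because each $z$ allows $O(|\cS|L)$ pairs $(S,b)$. We distinguish three cases.

\smallskip
\emph{Case 1: $Z_2<1$.} All the vectors of the block are parallel, so $Sbu'=S'b'u$. As $Sb\ne S'b'$, the value of $\kappa$ is $O(Q^2/B)$. We must have $u=bt$ and $u'=b't'$, where $St'=S't$ and $t,t'\ll x/B$. So the total number of such pairs of a row and a column is
\[
\ll|\cS|^2B^2\sum_{t\ll x/B}\tau(t)^2\le xB^{1+o(1)}.
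\]
These blocks contribute at most $xQ^2B^{o(1)}$, which is negligible.

\smallskip
\emph{Case 2: $Z_2\ge1$ and $Z_1>B^{3/4}$.} We first bound the measure of these blocks. If one of $\xi_1,\eta_1$ were zero, then the other would be a multiple of $\nu$, and by the third bound in \eqref{basis} it would be $o(|\nu|)$. So both are non-zero.

Given $\xi_1$ and $\eta_1$, there are at most $(\xi_1,\nu)$ values of $\rho$, and there are none unless $(\xi_1,\nu)\mid\eta_1$. So each $\xi_1$ allows $O(NB^{-3/4})$ pairs $(\eta_1,\rho)$. For each pair, \eqref{basis} confines $\sigma$ to a set of length $O(\Delta YB^{-3/4}/|\xi_1|)$. Summing over $\xi_1$, we see that these blocks have measure
\[
\ll LYNB^{-3/2}\le xB^{-1/2+o(1)}.
\]

Next we count the solutions of \eqref{local} with a given row. The identity $\xi_1\det(z,z')=z_2'v_1-z_2v_1'$ shows that
\[
Sb(\xi_1-z_2'm)=S'b'(\xi_1-z_2m').
\]
If both sides vanished, we would have $z_2\ne0$ and $m\mid\xi_1$. Since $m\mid\xi\cdot z$ and $\xi_1,\xi_2$ are coprime, this would give $m\mid z_2$, which is impossible as $|z_2|<M$. So $b'$ divides the non-zero integer $\xi_1-z_2'm$.

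There are $O(Z_2)\le B^{1/4+o(1)}$ choices for $z_2'$, and then $O(L)$ choices for $b'$. By $(*)$ there are then $O(1+Z_1/B)=B^{o(1)}$ choices for $z_1'$, and $S'$ is determined. In view of \eqref{kappa}, the block sum is at most $B^{5/4+o(1)}+Q^2B^{1+o(1)}$. These blocks contribute at most $xB^{3/4+o(1)}$, which is negligible.

\smallskip
\emph{Case 3: $Z_1\le B^{3/4}$.} Now $Z_2\ge B^{1/4-o(1)}\ge4G$, so Lemma \ref{random} applies. The block sum is the pairing, under a submatrix of $\bT(\xi)$, of two vectors with entries bounded by $1$.

Consider first the blocks for which $\xi$ is exceptional in Lemma \ref{random}. There are $O(L^2B^{-10}Y^2)$ possible triples $(Z_1,Z_2,\xi)$. The block contains a row, and $\xi\cdot z>Y$ for this row, so $\max|\xi_i|\ge Y/B\ge M$. The solutions $(\eta_1,\eta_2)$ of $\xi_1\eta_2-\xi_2\eta_1=\nu$ differ by multiples of $\xi$, so $O(N/M)$ of them satisfy \eqref{basis}. Each solution determines $\rho$ and confines $\sigma$ to a set of length $O(\Delta B)$. These blocks therefore have measure
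\[
\ll L^2B^{-9}Y^2N/M\le xB^{-7+o(1)}.
\]
Each block sum is at most $B^{2+o(1)}$, so their contribution is negligible.

In every remaining block, the block sum is $O(L\lambda^{K/2})$ times the total number of rows and columns in the block. Altogether there are $O(|\cS|Bx)$ rows and columns, and each belongs to a set of blocks of bounded measure. Hence these blocks contribute $O(L\lambda^{K/2}|\cS|Bx)$.

This proves \eqref{target}, and with it Lemma \ref{typeII} and Theorem \ref{t3}.

\end{document}
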